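# The secondary stable homology of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galatius, Kupers and Randal-Williams proved that the groups $H_d(\Gamma_{g,1},\Gamma_{g-1,1})$ are periodic just outside the Harer stable range, and asked for the limiting groups. We identify them with $\mathbb Z[1/6]$-coefficients by an analogue of the Madsen–Weiss theorem. They are the homology of $\Omega_0^\infty MTSO(2)$ with twisted coefficients, which come from the universal deformation of an $E_2$-algebra attached to the $A_2$ singularity. We deduce an explicit spectral sequence, the ranks of all the limiting groups, and the first $p$-torsion for every odd prime $p\equiv2\pmod 3$.

## 1. Introduction

### 1.1. Definition of the groups

Let $\Gamma_{g,r}$ be the mapping class group of the compact oriented surface $\Sigma_{g,r}$ of genus $g$ with $r$ boundary circles, which are fixed pointwise. By Harer stability, in the sharp form of [GKRW, Theorem B], the group $H_d(\Gamma_{g,1},\Gamma_{g-1,1})$ vanishes when
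$$e=3d-2g$$
is negative. The Madsen–Weiss theorem [MW] identifies the plus construction of the classifying space of $\Gamma_\infty=\operatorname{colim}\Gamma_{g,1}$ with $\Omega_0^\infty MTSO(2)$.

Galatius, Kupers and Randal-Williams [GKRW, Theorem A] constructed secondary stabilization maps
$$\varphi:H_d(\Gamma_{g,1},\Gamma_{g-1,1};k)\to H_{d+2}(\Gamma_{g+3,1},\Gamma_{g+2,1};k),$$
which are onto for $4d\le 3g$ and bijective for $4d\le 3g-4$. These maps preserve $e$. The *secondary stable homology* is
$$\mathcal S_e(k)=\operatorname*{colim}_{3d-2g=e}H_d(\Gamma_{g,1},\Gamma_{g-1,1};k).$$

### 1.2. Statement of results

Secondary stability is now known for other families. For example, Sierra [Si] proved it for the $\mathbb F_2$-homology of spin mapping class groups and quadratic symplectic groups. Randal-Williams [RW2] has placed it in a chromatic hierarchy. These theorems show that a limit is attained, but do not identify it.

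The computation of $\mathcal S_e$ is posed as a problem in the introduction of [GKRW]. It is shown there that $\mathcal S_0(\mathbb Z)=\mathbb Z$, that $\mathcal S_1(\mathbb Q)=0$, and that $\mathcal S_2(\mathbb Q)$ and $\mathcal S_4(\mathbb Q)$ are non-zero. Our first result identifies $\mathcal S_e$ for all $e$, away from the primes $2$ and $3$. Write $W_n=U(1)\wr\mathfrak S_n$ and $BW_{-1}=\emptyset$.

**Theorem A.** *Let $k=\mathbb Z[1/6]$, and let $\mathcal K_g$ be the local system of chain complexes on $\Omega_0^\infty MTSO(2)$ of Definition 3.6. There is a map*
$$C_*(\Gamma_{g,1},\Gamma_{g-1,1};k)\to C_*(\Omega_0^\infty MTSO(2);\mathcal K_g)$$
*which on $H_d$ is onto for $4d\le3g$ and bijective for $4d\le 3g-4$. For all $g$ and $d$ these maps give isomorphisms*
$$\mathcal S_{3d-2g}(k)\cong H_d(\Omega_0^\infty MTSO(2);\mathcal K_g).$$
*The system $\mathcal K_g$ has a complete decreasing filtration. If $(2g-4n)/3$ is an integer, the $n$-th layer is the constant system $C_*(BW_n,BW_{n-1};k)$ shifted up by that integer. The other layers are zero.*

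Here is the origin of $\mathcal K_g$. The Hochschild cochains of the category of matrix factorizations of $x^3$ form a framed $E_2$-algebra $A$, with homology $k[x]/(x^2)$ and $x$ in degree $-2/3$. It has a universal deformation $B$ over an $E_\infty$-ring $D$. The factorization homology $\int_{\Sigma_{g,1}}B$ is the tensor product of $B$ with an invertible $D$-module, and these invertible modules provide the twisting. The map in Theorem A is induced by the unit $k\to\int_{\Sigma_{g,1}}B$.

Our second result lists computational consequences.

**Theorem B.**

1. *For every $\mathbb Z[1/6]$-algebra $k$ there is a spectral sequence*
$$E^1_{n,e}=H_{(e+4n)/3}\big(\Omega_0^\infty MTSO(2)\times(BW_n,BW_{n-1});k\big)\Rightarrow\mathcal S_e(k),$$
*with $d^r:E^r_{n,e}\to E^r_{n+r,e-3}$. Groups with non-integral index are zero, and $E^1_{n,e}=0$ unless $0\le n\le 5e$.*
2. *The group $\mathcal S_e(\mathbb Q)$ vanishes for odd $e$. For even $e$, its dimension is the number of partitions of $e/2$ with no part congruent to $2$ modulo $3$.*
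3. *If $p\ge5$ is prime and $e<2p-9$, then $\mathcal S_e(\mathbb Z)$ has no $p$-torsion.*
4. *If $p\ge5$ is prime and $p\equiv2\pmod3$, then $\mathcal S_{2p-9}(\mathbb Z_{(p)})\cong\mathbb Z/p$.*

For example, $H_{2j+1}(\Gamma_{3j+1,1},\Gamma_{3j,1};\mathbb Z[1/6])\cong\mathbb Z/5$ for all $j\ge5$. We do not determine all the differentials in (1), and we do not treat the primes $2$ and $3$ or the spin groups.

The partitions in (2) are closely related to Faber's experimental count of tautological relations [Fa]. The link between those relations and the $A_2$ singularity is due to Pandharipande, Pixton and Zvonkine [PPZ]. Using Harer stability to control a field theory in higher genus is Teleman's idea [Te], in the semisimple case. We replace semisimplicity by an Azumaya condition of the kind studied in [BJSS, BW, BV]. The algebra $A$ is built from one of Lazarev's Moore algebras [La]; see [Dy] for the relation to matrix factorizations.

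The proof is a descent argument. The homology of $\Gamma_{g,1}$ with coefficients in $\int A$ is known for large $g$, by ordinary stability. We show that it is a Galois-like extension of the $\varphi$-periodic homology, whose group is the automorphism group of $A$. The deformation ring $D$ plays the role of the classifying space of this group.

### 1.3. Overview of the framework

In the proofs, $k$ is a localization of $\mathbb Z[1/6]$ or a field of characteristic other than $2$ and $3$.

**Degrees.** To avoid fractions we triple all degrees. Let $\mathcal D$ be the derived $\infty$-category of $\mathbb Z$-graded $k$-modules with a differential of degree $-3$, with the tensor product and the usual sign rule. An ordinary chain complex is placed in $\mathcal D$ by multiplying its degrees by $3$.

From now on, degrees are taken in $\mathcal D$. The shift $X[n]$ raises degrees by $n$, so the suspension is $\Sigma X=X[3]$. We write $X\ge a$ if $H_e(X)=0$ for $e<a$. All constructions are derived, commutative means $E_\infty$, and $\operatorname{Sym}$ denotes the free commutative algebra.

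Many objects have a second grading, the *genus*. We then write $H_{g,e}(X)=H_e(X(g))$, and lower bounds are understood to be uniform in $g$.

**Factorization homology.** A framed $E_2$-algebra $U$ is an $SO(2)$-homotopy fixed point in $E_2$-algebras. It determines a symmetric monoidal functor $S\mapsto\int_SU$ on oriented surfaces and embeddings. We use the following properties [AF, Ma].

- It satisfies $\otimes$-excision.
- It satisfies codescent for Weiss covers, that is, open covers such that every finite set lies in some member.
- It commutes with base change and with sifted colimits in $U$.
- If $U$ is free on $Y$, it is the complex of framed configurations in $S$ with labels in $Y$.

Define genus-graded objects by
$$M^U(n)(g)=C_*\Big(\Gamma_{g,n+1};\int_{\Sigma_{g,n+1}}U\Big)[-2g],\qquad R^U=M^U(0).$$
Number the boundary circles $\partial_0,\dots,\partial_n$. Boundary connected sum along $\partial_0$ makes $R^U$ an $E_2$-algebra and $M^U(n)$ a left module over it. For $U=k$ we write $R$ and $M(n)$. The unit of $U$ gives an $E_2$-map $R\to R^U$.

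Left and right $R$-modules are interchanged by a rotation, so statements about one have mirror images for the other.

The shift places $H_d(\Gamma_{g,1})$ in degree $3d-2g$. Hence $R$ is concentrated in bidegrees with $e\equiv g\pmod 3$. Every module therefore splits as $X_0\oplus X_1\oplus X_2$, according to $e-g$ modulo $3$. The stabilization class is $\sigma\in H_{1,-2}(R)$, and $X/\sigma$ denotes the cone of $\sigma$.

**Stability theorems.** We use the following results.

**(H)** An inclusion of connected surfaces with non-empty boundary, the smaller of genus $g$, induces an isomorphism on the ordinary homology $H_d$ of mapping class groups for $3d\le2g-2$ [Ha, Bo, RW1]; see [Wa, Theorem 1.1]. In particular, $M(n)/\sigma$ is bounded below uniformly in $n$. Also, $\Gamma_{g,r}$ is perfect for $g\ge3$.

**(S)** We have $R/\sigma\ge0$. The map $\varphi$ is an $R$-module endomorphism of $R/\sigma$ of bidegree $(3,0)$, and $H_{g,e}(R/(\sigma,\varphi))=0$ for $4e<g$ [GKRW]; see also [RW2, §1].

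### 1.4. Organization of the paper

Section 2 contains two lemmas on $R$-modules. In Section 3 we construct $A$, its deformation, and the systems $\mathcal K_g$. Section 4 is the geometric part of the proof and uses arc complexes with coefficients in $\int A$. Section 5 studies the automorphisms of $A$. Theorems A and B are proved in Sections 6 and 7.

## 2. Generic results on $R$-modules

The algebra $R$ is not bounded below, but $R/\sigma$ is. This suffices for connectivity estimates.

**Lemma 2.1.** *Let $J\ge a$ be a right module, and let $X$ be a left module with $X/\sigma\ge b$. Then $J\otimes_RX\ge a+b$.*

*Proof.* Since $\sigma$ lowers degrees, it kills $H_a(J)$. So there is a map to $J$ from a sum of copies of $(R/\sigma)[a]$, shifted in genus, which is onto on $H_a$. Its cone is $\ge a+1$ by (S). Iterating, $J$ has an exhaustive filtration whose layers are sums of copies of $(R/\sigma)[i]$ with $i\ge a$. Now tensor with $X$. ∎

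Call a module $N$ *negligible* if it vanishes in negative genus and $N(g)\ge c(g)$ for integers $c(g)$ tending to infinity. An example is $R/(\sigma,\varphi)$.

Regard $k=R(0)$ as a quotient of $R$. Call a right module $J$ *periodic* if it is bounded below and $J\otimes_Rk=0$. The right module
$$P=\varphi^{-1}R/\sigma$$
is periodic, because $\varphi$ raises the genus and $k/\sigma$ lies in genus $\le1$. Its homology is $H_{g,e}(P)=\mathcal S_e(k)$ for $e\equiv g\pmod3$.

**Lemma 2.2.** *If $J$ is periodic and $N$ is negligible, then $J\otimes_RN=0$.*

*Proof.* Let $N_{\ge g}$ be the submodule in genus $\ge g$. The quotient $N/N_{\ge g}$ is a finite extension of modules on which $R$ acts through $k$. Hence $J\otimes_RN\simeq J\otimes_RN_{\ge g}$. By Lemma 2.1, the connectivity of the latter tends to infinity with $g$. ∎

## 3. An $E_2$-algebra from the $A_2$ singularity

### 3.1. Construction of the $E_2$-algebra

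Let $k_t=k[t]/(t^2)$ with $|t|=-4$. Let $F_t$ be the strictly unital $A_\infty$-algebra over $k_t$ with basis $1,\varepsilon$, where $|\varepsilon|=-1$, whose only non-zero operations on copies of $\varepsilon$ are
$$m_1(\varepsilon)=t,\qquad m_3(\varepsilon,\varepsilon,\varepsilon)=1.$$
This is the Moore algebra with characteristic series $tx+x^3$ [La].

Its normalized Hochschild cochain complex is $k_t[[x]]\oplus k_t[[x]]\varepsilon$. Here $|x|=-2$, and $x^n$ is the $n$-cochain sending $(\varepsilon,\dots,\varepsilon)$ to $1$. The differential is $f\varepsilon\mapsto\pm(t+3x^2)f$. The Hochschild cochains are therefore an $E_2$-algebra $A_t$ with
$$H_*(A_t)=k_t[x]/(t+3x^2).$$
The normalized Hochschild chain complex consists of two copies of the graded $k_t$-dual of $k_t[x]$. The class $x$ acts by cap product, and the differential is again $\pm(t+3x^2)$. So the Hochschild chains are free of rank one over $A_t$.

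We use two results of Brav and Rozenblyum [BR, Introduction and §2], valid over a presentably symmetric monoidal base.

- The Hochschild chains of an algebra are a circle-equivariant module over the Hochschild chains of its Hochschild cochains.
- An $E_2$-algebra $U$ acquires a framed structure from a circle-equivariant module over its Hochschild chains, together with a circle-invariant vector which generates that module freely over $U$.

Shift the Hochschild chains of $F_t$ so that the generator has degree $0$. The obstructions to making it circle-invariant lie in positive degrees, where the homology vanishes. Thus $A_t$ is a framed $E_2$-algebra.

Let $F$ and $A$ be the reductions of $F_t$ and $A_t$ modulo $t$. Then $A$ is the Hochschild cochain algebra of $F$, and $H_*(A)=k[x]/(x^2)$. The associative algebra $H=\int_{S^1\times\mathbb R}A$ acts on $A=\int_{\mathbb R^2}A$. The following is the Azumaya property.

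**Proposition 3.1.** *The action map $H\to\operatorname{End}_k(A)$ is an equivalence.*

*Proof.* We may assume that $k$ is a field.

**Step 1.** Let $\mathcal C=\operatorname{Mod}_F$, and let $\mathcal E=\mathcal C\otimes_{\mathcal D}\mathcal C^\vee$ be the monoidal category of $F$-bimodules. Its unit $F$ has endomorphism algebra $A$.

Since $H_{-2}(F)=0$, the multiplication $F\otimes F\to F$ lifts to the fibre of $x:F\to F[2]$. This lift is an equivalence. Indeed, the fibre of the multiplication is freely generated as a left module by $\varepsilon\otimes1-1\otimes\varepsilon$, and the derivation $x$ sends this element to a generator of $F[-1]$.

It follows that the shifts of $F$ generate $\mathcal E$. Since $x^2=0$, the bimodule $F$ is a retract of the fibre of $x^2$, which is an extension of two free bimodules of rank one. So $F$ is compact, and $\operatorname{Mod}_A\simeq\mathcal E$ as monoidal categories [Lu, §§4.8.5, 7.1.2].

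**Step 2.** By excision, $\operatorname{Mod}_H$ is
$$\mathcal E\otimes_{\mathcal E\otimes\mathcal E^{\rm rev}}\mathcal E\simeq\mathcal C^\vee\otimes_{\mathcal E}\mathcal C.$$
Evaluation maps this category to $\mathcal D$. It becomes an equivalence after tensoring with $\mathcal C$, that is, on $F$-module objects. Every object $X$ of a $\mathcal D$-linear category is naturally a retract of $F\otimes X$. Hence evaluation is itself fully faithful and essentially surjective.

Thus $H\simeq\operatorname{End}(Y)$ for a finite-dimensional $Y$, and $A\simeq Y\otimes Y'$ as an $H$-module. The regular representation of $A$ factors through $H$, so $\dim H\ge2$. As $\dim A=2$, we get $\dim Y=2$ and $\dim Y'=1$. ∎

### 3.2. Factorization homology

Let $S$ be connected with $r\ge1$ boundary circles. Then $\int_SA$ is an $H^{\otimes r}$-module, so Proposition 3.1 gives a natural decomposition
$$\int_SA\simeq A^{\otimes r}\otimes\mathcal L(S).\tag{3.1}$$
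By excision, a subsurface $S$ of a larger surface can be replaced by $r$ discs at the cost of a factor $\mathcal L(S)$.

**Lemma 3.2.**

1. *Under the actions at the two boundary circles, $H$ is a free $A\otimes A$-module on a class $u$ of degree $2$.*
2. *The complex $\int_{\Sigma_{1,1}}A$ is a free $A$-module on the image $\omega$ of $u$, and its unit is $2x\omega$.*
3. *We have $\mathcal L(\Sigma_{g,n+1})\simeq k[2g+2n]$, with trivial action of $\Gamma_{g,n+1}$.*

*Proof.* The two actions on $H=\operatorname{End}(A)$ are composition with multiplication operators on either side. Let $u(x)=1$ and $u(1)=0$. Then $u,xu,ux,xux$ is a basis, and $1=xu+ux$. This proves (1).

Joining the two boundary circles by a band gives $\int_{\Sigma_{1,1}}A=H\otimes_{A\otimes A}A$, which proves (2).

The surface $\Sigma_{g,n+1}$ is a boundary connected sum of $g$ handles and $n$ annuli, which determines $\mathcal L$. The automorphisms of a shift of $k$ form the discrete group $k^\times$. So the action is trivial for $g\ge3$ by (H), and for smaller $g$ by restriction. ∎

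Thus $\omega\in H_{1,0}(R^A)$ and $\sigma=2x\omega$. Put
$$E=\omega^{-1}R^A,\qquad\text{so that}\qquad H_*(E)=k[x,\omega^{\pm1}]/(x^2)\otimes H_*(\Gamma_\infty).$$
In each genus, $E$ has homology $k$ in degrees $-2$ and $0$, and no other homology below degree $4$. Let $E^+$ be the part of $E$ in genus $\ge0$. By (H), the cone of $R^A\to E^+$ is negligible.

### 3.3. The universal deformation

A *filtered object* is a tower $F^0X\leftarrow F^1X\leftarrow\cdots$ with limit zero. We call the index the *weight* and write $|X|=F^0X$. Tensor products and colimits of filtered objects are completed. Unfiltered objects are placed in weight $0$.

A *local algebra* is a filtered commutative algebra $C$ with $\operatorname{gr}^0C=k$. A map of filtered $C$-modules is an equivalence if it becomes one after applying $-\otimes_Ck$, as one sees from the lowest non-zero layer of its cone.

Let $\operatorname{Def}(C)$ be the space of framed $E_2$-algebras $B$ in filtered $C$-modules with an equivalence $B\otimes_Ck\simeq A$. Put
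$$V=C_*(\mathbb{CP}^\infty)[-4].$$
Its homology has basis $\tau=v_0,v_1,v_2,\dots$, with $|v_j|=6j-4$.

**Proposition 3.3.** *The functor $\operatorname{Def}$ is corepresented by a local algebra $D$ with $\operatorname{gr}D\simeq\operatorname{Sym}(V)$, where $V$ has weight $1$.*

*Proof.* This is Schlessinger's construction. Below, $N$ is a filtered object in weights $\ge1$, and $k\oplus N$ is the split square-zero extension.

**Step 1.** Let $C'=C\times_{k\oplus N}k$. The functor
$$\operatorname{Mod}_{C'}\to\operatorname{Mod}_C\times_{\operatorname{Mod}_{k\oplus N}}\operatorname{Mod}_k$$
is fully faithful. Its right adjoint is conservative, again by inspection of the lowest non-zero layer. So it is a symmetric monoidal equivalence, and $\operatorname{Def}$ preserves such pullbacks. In particular, $\operatorname{Def}(k\oplus N)\simeq\Omega\operatorname{Def}(k\oplus\Sigma N)$ is the space of framed $E_2$-derivations $A\to A\otimes\Sigma|N|$.

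**Step 2.** Unframed derivations are corepresented by an $H$-module $L_A$, which lies in a cofibre sequence $H\to A\to\Sigma^2L_A$ [Fr, Theorem 1.1]. By Proposition 3.1, the first map is $A\otimes A^\vee\to A$, given by evaluation at $1$. Its fibre is $A[2]$, so $L_A\simeq A[-1]$.

Unframed derivations into $A\otimes X$ are therefore maps $k[-1]\to X$, naturally in $X$. Framed derivations are the $SO(2)$-fixed points of these. The action on $k[-1]$ is trivial, since its automorphism group is discrete. We conclude that
$$\operatorname{Def}(k\oplus N)\simeq\operatorname{Map}(V,N),$$
with $V$ in weight $1$. Consequently, a deformation over $C$ determines a Kodaira–Spencer map $V\to\cot(C)$ to the derived indecomposables of $C$.

**Step 3.** We construct deformations over local algebras $D_n$ whose Kodaira–Spencer maps have cones $Z_n$ in weights $>n$. Start with $D_0=k$.

Given $D_n$, let $N=\operatorname{gr}^{n+1}Z_n$. The map $\cot(D_n)\to Z_n\to N$ defines $D_n\to k\oplus N$, together with a trivialization of the induced deformation. By Step 1, the deformation lifts to $D_{n+1}=D_n\times_{k\oplus N}k$. In weights $\le n+1$, the sequence $\cot(D_{n+1})\to\cot(D_n)\to N$ is a cofibre sequence. Hence so is $Z_{n+1}\to Z_n\to N$, and $Z_{n+1}$ lies in weights $>n+1$.

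The limit $D$ carries a deformation with $V\simeq\cot(D)$. The map $\operatorname{Sym}(V)\to\operatorname{gr}D$ is an equivalence on indecomposables, and hence an equivalence by induction on the weight.

Finally, $\operatorname{Map}(D,C)\to\operatorname{Def}(C)$ is an equivalence for $C=k\oplus N$. It is one for every $C$, because $C$ is the limit of its truncations, and these are built by the pullbacks of Step 1. ∎

We will need the following estimates. Note that the weight $n$ part of $\operatorname{Sym}(V)/\tau$ is $C_*(BW_n,BW_{n-1})[-4n]$.

**Lemma 3.4.** *The weight $n$ part of $\operatorname{Sym}(V)/\tau$ is $\ge n/5$. For $n\ge2$ we have $\operatorname{Sym}^n(k[-1])\ge3$, and the connectivity of this object tends to infinity with $n$.*

*Proof.* It suffices to treat fields, and characteristic zero is clear. In characteristic $p\ge5$, the homology of a free commutative algebra is free graded-commutative on iterated Dyer–Lashof operations applied to a basis [CLM, Part I].

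An operation other than the $p$-th power multiplies the weight by $p$. It takes an even degree $e$ to a degree $\ge pe+3(2p-3)$, and an odd degree $e$ to a degree $\ge pe+3(p-2)$. So it increases the ratio of degree to weight. The first operation on $\tau$ gives degree $\ge2p-9\ge p/5$. The first operation on a class of degree $-1$ gives degree $\ge2p-6\ge4p/5$, and that class squares to zero. ∎

### 3.4. Construction of the local systems

Let $B$ be the universal deformation over $D$. Then $\operatorname{gr}B=\operatorname{gr}D\otimes A$. So $B$ is dualizable over $D$, and Proposition 3.1 and formula (3.1) hold for $B$.

From now on, $\mathcal L(S)$ denotes the resulting $D$-module. It is invertible by Lemma 3.2(3). Put $\mathcal L_1=\mathcal L(\Sigma_{1,1})$, and let $s\in B\otimes_D\mathcal L_1$ be the unit of $\int_{\Sigma_{1,1}}B$.

**Lemma 3.5.** *The class $s^2$ lifts to $F^1$. Its image in $\operatorname{gr}^1$ is $c\tau\omega^2$ with $c\in k^\times$.*

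*Proof.* In $\operatorname{gr}^0$ we have $s^2=4x^2\omega^2=0$. In $\operatorname{gr}^1$, the relevant degree is spanned by $\tau\omega^2$. Now apply the map $D\to k_t$ which classifies $A_t$. There $s=2x\omega$ for degree reasons, so $s^2=-\frac43t\omega^2$. Hence $c$ is a unit. ∎

Let $\overline D$ be the cone of multiplication by $s$, as a map $B\otimes_D\mathcal L_1^{-1}\to B$. By Lemma 3.2(2), the map $(1,s):D\oplus\mathcal L_1^{-1}\to B$ is an equivalence. So $\overline D$ is the cone of the map $\mathcal L_1^{-2}\to D$ given by the first component of $s^2$. Using Lemma 3.5, we refilter $\overline D$ by raising the weight of the source by one. Then
$$\operatorname{gr}\overline D\simeq\operatorname{Sym}(V)/\tau.$$

Excision gives $\Gamma_{h,1}$-equivariant equivalences $\mathcal L(\Sigma_{h+1,1})\simeq\mathcal L(\Sigma_{h,1})\otimes_D\mathcal L_1$. So the modules $\mathcal L(\Sigma_{h,1})\otimes_D\mathcal L_1^{-h}$ form a local system $\mathcal L_\infty$ on $B\Gamma_\infty$ with fibre $D$. The group $\pi_0\operatorname{Aut}_D(D)$ is abelian. Hence $\mathcal L_\infty$ extends uniquely over the plus construction $\Omega_0^\infty MTSO(2)$. Its associated graded is constant.

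**Definition 3.6.** The local system $\mathcal K_g$ is the part of
$$|\overline D\otimes_D\mathcal L_1^{\,g}\otimes_D\mathcal L_\infty|$$
in degrees divisible by $3$, regarded as an ordinary chain complex.

It has the filtration described in Theorem A.

## 4. Arc complexes with coefficients

### 4.1. The resolution

Let $S=\Sigma_{g,n+1}$ with $n\ge1$. Fix intervals $b_0\subset\partial_0$ and $b_1\subset\partial_n$, away from the interval where $R$ acts. Let $X(S)$ be the semisimplicial set whose $m$-simplices are isotopy classes of systems $\alpha$ of $m+1$ disjoint arcs from $b_0$ to $b_1$ with connected complement. The arcs are ordered along $b_0$. Harer proved that $X(S)$ is $(2g-1)$-connected [Ha, Theorem 1.4]; see also [Wa, §4].

The space of representatives of an isotopy class is contractible [Gr]. So $\alpha\mapsto\int_{S\setminus\alpha}U$ is an equivariant coefficient system. Let $q^U(S)$ be the cone of
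$$\operatorname*{colim}_{\alpha\in X(S)}\int_{S\setminus\alpha}U\to\int_SU.$$
Taking homotopy orbits and shifting by $[-2g]$ gives a cofibre sequence of left $R^U$-modules
$$\|M^U_\bullet(n)\|\to M^U(n)\to Q^U(n).$$
For $U=k$, Harer's theorem gives $Q(n)(g)\ge4g+3$. Thus
$$Q(n)\text{ is negligible, and }Q(n)/\sigma\ge3.\tag{4.1}$$

An orbit of $m$-simplices is determined by the permutation $\pi\in\mathfrak S_{m+1}$ which records the order of the arcs along $b_1$. Cutting along the arcs replaces $\partial_0$ and $\partial_n$ by $c(\pi)\le m+1$ circles. It lowers the genus by $\gamma(\pi)=(m+c(\pi)-1)/2\le m$. By Shapiro's lemma, up to shifts of genus,
$$M^U_m(n)\simeq\bigoplus_{\pi\in\mathfrak S_{m+1}}M^U(n+c(\pi)-2)[-2\gamma(\pi)],\qquad M^U_0(n)\simeq M^U(n-1).\tag{4.2}$$

**Proposition 4.1.** *We have $\omega^{-1}Q^A(n)=0$.*

*Proof.* We construct an operator which is both zero and invertible.

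**Step 1.** We find a connected surface $S'$ with two boundary circles and a class $u'\in H_*(\int_{S'}A)$ with two properties: it generates $\int_{S'}A$ freely over $A\otimes A$, and it maps to zero in $q^A(S')$.

Choose disjoint radial arcs $\alpha_0,\alpha_1,\dots$ in the annulus $\Sigma_{0,2}$. Their complements form a Weiss cover. So, for some $r$, the class $u$ of Lemma 3.2 lifts to
$$\operatorname*{colim}_{\emptyset\ne I\subset\{0,\dots,r\}}\int_{\Sigma_{0,2}\setminus\alpha_I}A,\qquad\alpha_I=\bigcup_{i\in I}\alpha_i.$$
Remove a disc from each of the $r+1$ regions between these arcs, and glue in $Y=\Sigma_{0,r+1}$. Call the result $S'$. The arcs now have connected complement, so they form a simplex of $X(S')$. By (3.1),
$$\int_{S'\setminus\alpha_I}A\simeq\int_{\Sigma_{0,2}\setminus\alpha_I}A\otimes k[2r],$$
naturally in $I$, including $I=\emptyset$. The class $u'$ corresponding to $u$ has both properties.

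**Step 2.** Form $S*S'$ by joining $\partial_0$ and $\partial_n$ to the two boundary circles of $S'$ by two bands. Attach the bands next to the intervals $b_0$ and $b_1$, so that the intervals of the two surfaces are concatenated.

The union of an arc system in $S$ and one in $S'$ again has connected complement. So the join of $X(S)$ and $X(S')$ maps to $X(S*S')$. This gives an equivariant product
$$q^A(S)\otimes q^A(S')\to q^A(S*S').$$
Gluing on $S'$ with the label $u'$ defines an operator on $M^A(n)$, on $M^A_\bullet(n)$, and on $Q^A(n)$. It commutes with $\omega$. On $Q^A(n)$ it is the product with the image of $u'$ in $q^A(S')$, so it is zero.

**Step 3.** By excision and the first property of $u'$, the operator is an equivalence on each coefficient complex $\int_{S\setminus\alpha}A$. It preserves the permutation $\pi$. On stabilizers it is induced by an inclusion of connected surfaces. By (H) and Lemma 3.2(3), it is therefore an equivalence on $\omega^{-1}M^A(n)$ and on each $\omega^{-1}M^A_m(n)$. Hence it is an equivalence on $\omega^{-1}Q^A(n)$. ∎

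### 4.2. Base change to $E$

**Theorem 4.2.** *The module $E$ is periodic. For all $n\ge0$, the action map*
$$E\otimes_RM(n)\to\omega^{-1}M^A(n)$$
*is an equivalence.*

*Proof.* Let $\Phi(n)$ be the cone of this map, so that $\Phi(0)=0$. The $\Phi(n)$ have a common lower bound, by (H), Lemma 2.1 and Lemma 3.2(3).

**Claim.** If $\Sigma E\otimes_RQ(n)\ge b$ for all $n\ge1$, then $\Phi(n)\ge b$ for all $n$.

Suppose not. Let $\nu<b$ be the least degree in which some $\Phi(n)$ has homology, and choose the least such $n$. Proposition 4.1 gives a cofibre sequence
$$\|\Phi_\bullet(n)\|\to\Phi(n)\to\Sigma E\otimes_RQ(n).$$
Filter the first term by skeleta and use (4.2). The zeroth layer is $\Phi(n-1)\ge\nu+1$. For $m\ge1$, the $m$-th layer is $\ge\nu+3m-2m\ge\nu+1$. So $H_\nu(\Phi(n))=0$, a contradiction. This proves the claim.

Since $E\ge-2$, Lemma 2.1 and (4.1) allow $b=4$. In particular, the degree $2$ class $u\in H_*(\omega^{-1}M^A(1))$ comes from $E\otimes_RM(1)$.

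Joining the two boundary circles by a band defines $M^U(1)\to R^U$, naturally in $U$. For $U=A$ this map sends $u$ to $\omega$. For $U=k$ it lands in the positive genus part $R_{>0}$. Therefore some power $\omega^j$ lies in the image of $R^A\otimes_RR_{>0}\to R^A$.

Base change along the $E_2$-map $R\to R^A$ is monoidal. So multiplication by $\omega^j$ on $R^A\otimes_Rk$ factors through the base change of $R_{>0}\otimes_Rk\to k$. This last map is null, since its source lies in positive genus. Hence $E\otimes_Rk=0$, and $E$ is periodic.

Lemma 2.2 and (4.1) now give $E\otimes_RQ(n)=0$. So the claim applies with every $b$. ∎

Since $A$ is dualizable, the functor $C\mapsto A\otimes C$ from commutative algebras to framed $E_2$-algebras has a left adjoint $U\mapsto O(U)$. The universal map $U\to A\otimes O(U)$ induces an algebra map $R^U\to R^A\otimes O(U)$.

**Corollary 4.3.** *For every framed $E_2$-algebra $U$, the induced map $E\otimes_RR^U\to E\otimes O(U)$ is an equivalence.*

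*Proof.* Both sides preserve sifted colimits, so we may take $U$ free on an object $Y$. Then
$$R^U=\bigoplus_n(M(n)\otimes Y^{\otimes n})_{h\mathfrak S_n},\qquad O(U)=\operatorname{Sym}(A^\vee\otimes Y).$$
The map is induced by the equivariant maps
$$E\otimes_RM(n)\to\omega^{-1}M^A(n)\to E\otimes(A^\vee)^{\otimes n},$$
where the second is adjoint to filling in $n$ discs. The first is an equivalence by Theorem 4.2. The second is an equivalence because $X\simeq\operatorname{Hom}(A,X\otimes_HA)$ for every right $H$-module $X$, by Proposition 3.1. ∎

## 5. Automorphisms of $A$

In this section $k$ is an algebraically closed field. We study the commutative algebra $O=O(A)$, which corepresents the endomorphisms of $A$.

**Lemma 5.1.** *There is a cofibre sequence of left modules $R/\sigma^2\to E_0^+\to Z$ with $Z/\sigma\ge3$. If $J$ is bounded below and $J\otimes_RE_0^+=0$, then $J=0$.*

*Proof.* The unit extends over $R/\sigma^2$ because $\sigma^2=0$ in $E$.

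Below degree $3$, the homology of $E_0^+/\sigma$ is one-dimensional in the bidegrees $(3j,0)$ and $(3j+2,-1)$ for $j\ge0$, and zero elsewhere. For $j=0$ these classes come from $(R/\sigma^2)/\sigma$. The first is the unit. The second arises from $\sigma=2x\omega$, which is killed by $\sigma$ already in $R/\sigma^2$. By Theorem 4.2 and Lemma 2.2, $\varphi$ acts invertibly on $E/\sigma$. So the classes are in the image for all $j$.

The object $(R/\sigma^2)/\sigma$ is an extension of $R/\sigma$ and a copy of $(R/\sigma)[-1]$ shifted by two in genus. By (S), $H_{*,0}(R/\sigma)$ is spanned by the classes $\varphi^j(1)$. Hence $(R/\sigma^2)/\sigma\ge-1$, and its homology in degree $-1$ is no larger than that of $E_0^+/\sigma$ in any genus. The map is thus onto in degrees $\le2$ and injective in degrees $\le-1$. This gives $Z/\sigma\ge3$.

Suppose now that $J\ne0$ has lowest degree $a$ and that $J\otimes_RE_0^+=0$. Then $J/\sigma^2\simeq\Sigma^{-1}J\otimes_RZ\ge a$ by Lemma 2.1. But $\sigma^2$ kills $H_a(J)$, so $J/\sigma^2$ has non-zero homology in degree $a-4+3=a-1$. This is a contradiction. ∎

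For $\zeta\in\mu_3(k)$, multiplication by $\zeta^e$ in degree $e$ is a monoidal automorphism of the identity functor of $\mathcal D$. It gives an automorphism of $A$, and so a map $O\to k$.

**Lemma 5.2.** *The algebra $O$ is a product of three copies of an algebra $O^0$, indexed by these three points. Below degree $3$, the homology of $O^0$ is spanned by $1$ and one class of degree $-1$.*

*Proof.* Corollary 4.3 and Lemma 2.2 give $E\otimes O\simeq E\otimes_RE^+$. Multiplication by $\omega$ identifies the three summands of $E^+$, up to shifts of genus and negligible modules. There is a cofibre sequence
$$E/\sigma^2\to E\otimes_RE_0^+\to E\otimes_RZ,$$
whose last term is $\ge1$ by Lemma 2.1. In each genus, the first term has homology $k$ in degrees $-3,-2,-1,0$, and none below.

Put $o_i=\dim H_i(O)$. Comparing dimensions in degrees $\le0$ gives $o_i=0$ for $i\le-2$, and
$$o_{-1}=3,\qquad o_0\le3,\qquad o_{-1}+o_1\le3,\qquad o_0+o_2\le3.$$
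The diagonal matrix coefficient of $x$ under $A\to A\otimes O$ lies in $H_0(O)$, and takes the value $\zeta$ at the point $\zeta$. Hence $H_0(O)=k^3$ and $o_1=o_2=0$. The resulting three factors of $O$ are permuted transitively by $\mu_3$. ∎

Let $O_D$ be the filtered commutative $D$-algebra which corepresents
$$C\mapsto\operatorname{Map}(A,|B\otimes_DC|).$$
Then $O_D\otimes_Dk=O$. The three points give a map of $D$-algebras $O_D\to k^3$.

**Proposition 5.3.** *Let $Y$ be a filtered $D$-module with each layer bounded below. Then $|Y\otimes_DO_D|\to|Y\otimes_Dk|^3$ is an equivalence.*

*Proof.* **Step 1.** We show that $O^0$ is a cell algebra with one cell of degree $-1$ and all other cells of degree $\ge3$.

By Lemmas 3.4 and 5.2, there is a map $\operatorname{Sym}(k[-1])\to O^0$ with cone $\ge3$. Suppose that $C\ge-1$ and that $C\to O^0$ has cone $\ge n\ge3$. Attach cells of degree $n$ along a basis of the $n$-th homology of the cone, obtaining $C'$. The cone of $C\to C'$ is filtered by the tensor products of $C$ with positive symmetric powers of the new cells, so it is $\ge n-1$. Boundary maps have degree $-3$. So the long exact sequence shows that $C'\to O^0$ has cone $\ge n+1$. Now iterate.

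**Step 2.** We treat $Y=k$. The local algebra $G=k\otimes_Dk$ corepresents $\Omega\operatorname{Def}$. The value of this functor on $C$ is the space of automorphisms of the trivial deformation, which is the space of augmented maps $O^0\to|C|$. So $G$ is the initial local algebra with an augmented map $O^0\to|G|$. We must show that this map is an equivalence.

If completeness is not required, the initial such filtered algebra is obtained by putting each cell of $O^0$ in weight $1$. Its underlying algebra is $O^0$. Its stage $F^w$ has an exhaustive filtration whose layers are the summands of weight $\ge w$ of the free algebra on the cells. By Step 1 and Lemma 3.4, the connectivity of $F^w$ tends to infinity with $w$. So this filtered algebra is already complete, and equals $G$. By the symmetry under $\mu_3$, we obtain $O\simeq|G|^3$.

**Step 3.** Let $J$ be the fibre of $O_D\to k^3$. By Step 2, $|k\otimes_DJ|=0$, and the connectivity of $F^w(k\otimes_DJ)$ tends to infinity. Tensoring with a bounded below complex therefore needs no completion, so $|\operatorname{gr}^iY\otimes_DJ|=0$ for all $i$. Taking extensions and then the limit over the truncations of $Y$ gives $|Y\otimes_DJ|=0$. ∎

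## 6. Proof of Theorem A

**Step 1. Construction of the map.** The unit of $B$ gives a map $\mathcal L_1\to B\otimes_D\mathcal L_1=\int_{\Sigma_{1,1}}B$, and hence a map $\mathcal L_1[-2]\to R^B(1)$ lifting $\omega$. Since $R^B$ is an $E_2$-algebra, multiplication by it is a bimodule map. Let $T$ be the telescope which inverts this map. It is a filtered $R^B$-bimodule under $R$, and
$$\operatorname{gr}T=\operatorname{gr}D\otimes E,\qquad T(g)=C_*(\Gamma_\infty;B\otimes_D\mathcal L_1^{\,g}\otimes_D\mathcal L_\infty)[-2g].$$

Left multiplication by $\sigma$ is multiplication by $s$ on the coefficients, followed by the map induced by adding a handle. The latter is an equivalence, by (H) applied to the associated graded. Hence
$$(|T_0|/\sigma)(g)\simeq C_*(\Omega_0^\infty MTSO(2);\mathcal K_g)[-2g].\tag{6.1}$$
By Lemma 3.4, the right-hand side needs no completion, is $\ge0$, and commutes with change of coefficients.

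The map $\varphi$ is invertible on $E/\sigma$. So it is invertible on $\operatorname{gr}T/\sigma$, and therefore on $|T|/\sigma$. Thus $R\to|T_0|$ induces a map of right modules
$$f:P\to|T_0|/\sigma.$$
We show that $f$ is an equivalence. It suffices to do so after base change to each algebraically closed field of characteristic other than $2$ and $3$. So we now assume that $k$ is such a field.

**Step 2. Removing completions.** Let $X$ be a left module with $X/\sigma$ bounded below. We claim that the map
$$|T|\otimes_RX\to|T\otimes_RX|,$$
whose target is completed, is an equivalence modulo $\sigma$.

By Lemma 3.5, left multiplication by $\sigma^2$ lifts to a right-linear endomorphism of $T$ which raises the weight by one. Its cone $T'$ has associated graded $(\operatorname{Sym}(V)/\tau)\otimes E$. By Lemma 3.4, the connectivity of $F^wT'$ tends to infinity. By Lemma 2.1, so does that of $F^wT'\otimes_RX$. Hence $T'\otimes_RX$ needs no completion. So $\sigma^2$, and therefore $\sigma$, acts invertibly on the cone of the displayed map. This proves the claim.

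Taking $X=k$ and using Theorem 4.2, we see that $|T|/\sigma$ is periodic. So the cone $J$ of $f$ is periodic.

**Step 3. Tensoring with $R^A$.** The universal map $A\to|B\otimes_DO_D|$ induces a map of filtered $D$-modules
$$T\otimes_RR^A\to T\otimes_DO_D.$$
After applying $-\otimes_Dk$, this is the equivalence of Corollary 4.3. So it is an equivalence. Proposition 5.3 then gives
$$|T\otimes_RR^A|\simeq E^3.$$
Let $m_j:|T\otimes_RR^A_j|\to E$ be reduction to weight $0$ followed by multiplication. The automorphism $\zeta$ acts on $R^A_j$ by $\zeta^{e+2g}=\zeta^j$. So the last equivalence has matrix $(\zeta^jm_j)_{\zeta,j}$. The Vandermonde matrix $(\zeta^j)$ is invertible, so each $m_j$ is an equivalence. In particular, $|T_0\otimes_RR^A_0|\simeq E_0$.

**Step 4. Conclusion.** Consider
$$P\otimes_RR^A_0\xrightarrow{\,f\,}(|T_0|/\sigma)\otimes_RR^A_0\to E_0/\sigma.$$
The second map is an equivalence by Steps 2 and 3. The composite is the $\varphi$-localization of $R^A_0/\sigma\to E_0/\sigma$. In each fixed degree, this map is bijective on homology in large genus, by (H). So the composite is an equivalence too.

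Hence $J\otimes_RR_0^A=0$. Lemma 2.2 gives $J\otimes_RE_0^+=0$, and Lemma 5.1 gives $J=0$. So $f$ is an equivalence.

Together with (6.1), this identifies the secondary stable homology. The ranges in Theorem A are those of $\varphi$ recalled in Section 1.1. ∎

## 7. Proof of Theorem B

**Part (1).** The equivalence $f$ holds at chain level, so it may be tensored with any $\mathbb Z[1/6]$-algebra. Use the spectral sequence of the filtration of $\mathcal K_g$. Lemma 3.4 gives the vanishing range, and hence convergence.

**Part (2).** Rationally, the homology of $\Omega_0^\infty MTSO(2)$ is polynomial on classes of degrees $6i$ for $i\ge1$. That of $\operatorname{Sym}(V)/\tau$ is polynomial on the classes $v_j$, of degrees $6j-4$ for $j\ge1$. All these degrees are even, so the spectral sequence degenerates. Their halves are the positive integers not congruent to $2$ modulo $3$, each occurring once.

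**Part (3).** Take $k=\mathbb Z_{(p)}$. The spectrum $MTSO(2)$ has only even cells, of dimension $\ge-2$. So, below ordinary degree $2p-5$, the space $\Omega_0^\infty MTSO(2)$ has the $p$-local homology of $\prod_{i\ge1}K(\mathbb Z,2i)$, which is free and even there. In $\mathcal D$, this covers all degrees $\le2p-6$.

By the proof of Lemma 3.4, every odd class of degree $\le2p-6$ in the mod $p$ homology of $\operatorname{Sym}(V)/\tau$ is a polynomial in the $v_j$ times $\beta Q^1\tau$. The class $\beta Q^1\tau$ has weight $p$ and degree $2p-9$. It is the reduction of a generator of $H_{2p-3}(\mathfrak S_p;\mathbb Z_{(p)})=\mathbb Z/p$. It follows that $E^1$ is free and even in degrees $<2p-9$. In degree $2p-9$ it is $\mathbb Z/p$, concentrated in weight $p$.

By part (2), all differentials have torsion image. By induction on the page, no differential has non-zero image in a degree $<2p-9$. So in these degrees $E^\infty$ is a subgroup of $E^1$, and is free.

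**Part (4).** The group $\mathbb Z/p$ in degree $2p-9$ supports no differential, since the possible targets are torsion-free. It can only be hit from degree $2p-6$ and weight $<p$.

Since $p\equiv2\pmod3$, we have $2p-6\equiv4\pmod6$. In this range, classes of weight $0$ have degree divisible by $6$, while $|v_j|\equiv2\pmod6$. In weights $<p$, the homology of $\operatorname{Sym}(V)$ is the ordinary symmetric algebra. So every possible source is a sum of products $v_jy$, with $j\ge1$ and both factors of degree $\le2p-8$.

The class $y$ is a permanent cycle, because $E^1$ has no odd classes below degree $2p-9$. For $n\le p$, the complex $\operatorname{Sym}^n(V)$ also has no odd classes below that degree. So $v_j$ lifts to $F^1D/F^{p+1}D$. Our filtered complex is a summand of a filtered $D$-module, so $v_jy$ lifts to a cycle modulo $F^{p+1}$. No differential from it can therefore reach weight $p$. Hence the group $\mathbb Z/p$ survives. ∎
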